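\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Fast flow averaging for the Navier--Stokes equations and the strong form of Kolmogorov's conjecture on attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On every rectangular torus of dimension two or three, we find a nonempty open set of forces for which the Navier--Stokes equations have an asymptotically stable steady state at all large Reynolds numbers. Thus the strong form of Kolmogorov's conjecture on minimal attractors fails even for generic forces. The steady state is described by an equation on a graph, obtained by averaging the force over the level sets of a first integral of the flow that the force produces. On suitable closed surfaces, its basin of attraction does not shrink as the Reynolds number grows.
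\end{abstract}

\section{Introduction}

Consider a viscous fluid that fills a flat torus and is stirred by a force $f$, independent of time and of the viscosity $\nu$. Its velocity satisfies
\begin{equation}\label{ns}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \operatorname{div}u=0,\qquad \int u=0.
\end{equation}
If we measure time in units of $\nu^{-1}$ and velocity in units of $\nu$, we obtain
\begin{equation}\label{nsR}
\partial_tu+u\cdot\nabla u+\nabla p=\Delta u+Rf,\qquad R=\nu^{-2}.
\end{equation}
For small $R$, a single steady state attracts all solutions. One expects such laminar regimes to lose their stability as $R$ grows.

Kolmogorov expressed this expectation in terms of {\em minimal attractors}, that is, attractors containing no smaller ones. The weak form of his conjecture says that the largest dimension of a minimal attractor tends to infinity as $\nu\downarrow0$. The strong form says that even the smallest one does. In particular, it asserts that no stable steady state survives. The conjectures are discussed by Arnold in \cite{A91} and are recorded as open, in both two and three dimensions, in \cite{AK}. Lower bounds for the dimension of the global attractor, such as those of \cite{BV}, do not decide them, because the global attractor contains all unstable manifolds.

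The class of forces has to be specified, since exceptional examples have long been known. Meshalkin and Sinai \cite{MS} proved that a sinusoidal shear flow on a short two-dimensional torus is linearly stable for every viscosity. Marchioro proved that it is globally attracting \cite{M1}, and later found a larger family of special forces with stable steady states \cite{M2}. In three dimensions the sinusoidal flow is treated by Li, Wei and Zhang \cite{LWZ}; for flows between walls, see Romanov \cite{Ro}. These examples rest on an explicit flow that solves the Euler equations and is a steady state for every $\nu$. A general perturbation of the force destroys this structure. Stability thresholds such as the one in \cite{LWZ} shrink as $\nu\downarrow0$, so they do not cover a perturbation of fixed size. The question is therefore whether the conjecture holds for {\em typical} forces. To our knowledge, it has not been answered in either dimension.

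We show that, for the strong form, the answer is negative. The idea comes from the paper \cite{CF} of Cerrai and Freidlin, which builds on \cite[Chapter 8]{FW}. They prove that a prescribed fast Hamiltonian flow replaces an {\em arbitrary} source by its average over the connected components of the level sets, so that the limiting equation lives on a graph. The source need not respect the flow, and it need not vanish near the degenerate level sets, which are treated separately. We apply this principle when the fast flow is itself the unknown. The flow then averages out precisely the part of the force that would destroy its structure.

On the torus, the first integral is the vertical coordinate $z$ and the graph $\Gamma$ is a circle. If $f^\wedge(z)$ is the average of $f$ over a level set, the equation on the graph is $-U''=f^\wedge$. Our main result, Theorem \ref{main}, concerns all forces in a fixed $C^{10}$ neighborhood of
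\begin{equation}\label{f0}
f_a=(\cos z+9a\cos3z,\ \sin z-9a\sin 3z,\ 0),
\end{equation}
where $a>0$ is small. For each of them and for {\em every} $\nu\in(0,1]$, equation \eqref{ns} has an exponentially stable steady state $u_\nu$, with
\[
\|\nu u_\nu-U\|_\infty\leq C\nu^{4/3}.
\]
This holds on every rectangular three-dimensional torus, including the cubic one, and no symmetry is imposed on the force or on the perturbations. The two-dimensional case follows from it. A stable steady state is a minimal attractor of dimension zero, so the forces that satisfy the strong conjecture are not even dense.

The difficulty is that averaging fails on the dense set of levels where $U(z)$ has a rational direction. There the steady state has critical layers, whose velocity in \eqref{nsR} is of order $R^{1/3}$. In three dimensions these layers couple oblique waves with a strength that does not tend to zero. A similar balance appears in the formal theory of \cite{GC}. For this reason, we cannot lose even a factor $\log R$ in the linear estimates.

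In Section \ref{sec3} we study the advection-diffusion operator, by means of an auxiliary scale function and an Agmon estimate, as in \cite{Sh}. In Section \ref{sec4} we prove a uniform estimate for the Orr--Sommerfeld equation. We use Arnold's quadratic form \cite{A66} and a compactness argument modeled on the limiting absorption principle of Wei, Zhang and Zhao \cite{WZZ}. Closely related viscous estimates are found in \cite{LWZ} and \cite{BCJ}. In Sections \ref{sec5} and \ref{sec6} we introduce norms in which the interaction with the critical layers is bounded, and we prove the main result.

The basin of attraction obtained in this way depends on $\nu$. In Section \ref{sec7} we show that, on suitable surfaces, the conjecture fails on an open set of forces with a basin of fixed relative size. There the level sets are unknown and the equation on the graph is nonlinear. It is the forced version of Batchelor's condition on closed streamlines \cite{Ba}; see \cite{GXX} for recent work on selection principles of this kind.

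We close by noting what is not proved. Our steady states may coexist with turbulent attractors, and we make no claim about the weak form of the conjecture. We also do not consider domains with no-slip walls.

\section{Notations and preliminaries}

After a change of scale, any rectangular three-dimensional torus can be written as
\[
\mathbb T^3=(\mathbb R/\ell_1\mathbb Z)\times(\mathbb R/\ell_2\mathbb Z)\times\Gamma,\qquad \Gamma=\mathbb R/2\pi\mathbb Z,\qquad \ell_1,\ell_2\leq2\pi.
\]
Its points are denoted by $(x,z)$. The force $f$ and all velocities are divergence free and have zero mean, and $R\geq1$. For functions of $z$, integrals are over $\Gamma$ and $\|\cdot\|_p$ is the norm of $L^p(\Gamma)$. The constants in $\lesssim$ and $\asymp$ do not depend on $R$, on the parameters $k,\beta,c$ introduced below, or on the profile within the class under consideration.

\subsection{The equation on the graph and the linearized problem}

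The average $f^\wedge$ of $f$ with respect to $x$ is horizontal. Let $U$ be the solution of $-U''=f^\wedge$ with zero mean, and set $B(v,w)=v\cdot\nabla w+w\cdot\nabla v$. Then $RU+v$ is a steady state of \eqref{nsR} if and only if
\begin{equation}\label{veq}
-\Delta v+RB(U,v)+\nabla p=R(f-f^\wedge)-\tfrac12B(v,v).
\end{equation}
This leads us to the linear problem
\begin{equation}\label{lin}
sw-\Delta w+RB(U,w)+\nabla p=q,\qquad \operatorname{div}w=0,\qquad s\in i\mathbb R,
\end{equation}
which splits into modes $w(z)e^{ik\cdot x}$. If $k\neq0$, then $\ka=|k|\geq1$. We denote by $w_\parallel,w_\perp,w_3$ the components along $k$, along $k^\perp$ and along the vertical. We put
\[
V=U_\parallel,\quad W=U_\perp,\quad \beta=R\ka,\quad s=-i\beta c,\quad b=\beta(V-c),\quad \A=-\partial_z^2+\ka^2+ib.
\]
Write $w_\parallel=\phi'$, $w_3=-i\ka\phi$ and $\omega=-\phi''+\ka^2\phi$. By eliminating the pressure, we get the Orr--Sommerfeld and Squire equations
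\begin{equation}\label{os}
\A\omega+i\beta V''\phi=F:=i\ka q_3-q_\parallel',\qquad \A w_\perp=q_\perp+i\beta W'\phi.
\end{equation}
The operator $\A$ is invertible, since its real part is positive, and it is symmetric for the pairing $\int gh$. The first equation in \eqref{os} is equivalent to
\begin{equation}\label{T}
\T\phi:=-\phi''+\ka^2\phi+i\beta\A^{-1}(V''\phi)=\A^{-1}F.
\end{equation}

\subsection{The profiles}

Let $\mathcal V$ be a small $C^3$ neighborhood of the set of translates of $\cos z$. Each $V\in\mathcal V$ has exactly two critical points, satisfies $|V|>1/2$ wherever $|V'|<1/2$, and obeys
\begin{equation}\label{geom}
|V'|+|V''|\asymp1,\qquad |V'|^2\asymp\dist(V,\{\min V,\max V\}),\qquad |\{|V-c|\leq t^2\}|\lesssim t,
\end{equation}
for all $c\in\mathbb R$ and $t>0$.

\begin{Definition}
A pair $(V_0,\ka_0)$, with $V_0\in\mathcal V$ and $\ka_0\geq1$, is admissible if $V_0''=-KV_0$ for a smooth function $K>0$, and the forms
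\[
Q_1(\phi)=\int|\phi'|^2+(\ka^2-K)|\phi|^2,\qquad
Q_2(\zeta)=\int\frac{|\zeta'|^2+\ka^2|\zeta|^2}{K}-\Big(1+\frac12\Big(\frac1K\Big)''\Big)|\zeta|^2
\]
are positive definite on $H^1(\Gamma)$ for $\ka=\ka_0$, and hence for all $\ka\geq\ka_0$.
\end{Definition}

The pair $(\cos z,\sqrt2)$ is admissible, with $K=1$. So is the pair $(V_a,1)$, where $V_a=\cos z+a\cos3z$ and $a>0$ is small. Indeed, in this case
\[
K=\frac{1+9a(2\cos2z-1)}{1+a(2\cos2z-1)}.
\]
For $a=0$ and $\ka=1$, both forms are the Dirichlet integral, whose lowest eigenvalue is zero and simple, with constant eigenfunction. The means of $1-K$ and of $1/K-1$ are $8a+O(a^2)$. By first order perturbation theory, the lowest eigenvalue of each form is $8a+O(a^2)>0$.

\subsection{The scales of the critical layers}

Until the end of Section \ref{sec4}, $V\in\mathcal V$, $\ka\geq1$, $\beta>0$ and $c\in\mathbb R$ are arbitrary. We define
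\begin{gather*}
d=\dist(c,\{\min V,\max V\})^{1/2}+\beta^{-1/4}+\ka\beta^{-1/2},\qquad D=(d^2+|V-c|)^{1/2},\\
\mu=\ka+(\beta d)^{1/3},\qquad m=(\mu^2+|b|)^{1/2}.
\end{gather*}
Here $d$ and $\mu$ are numbers, while $D$ and $m$ are functions of $z$. Directly from the definitions,
\begin{equation}\label{s1}
\mu d\geq1,\qquad \beta\max(1,\ka d)\leq\mu^4,\qquad \mu^2\leq4\beta d^2,\qquad \beta D\leq2\mu^2m.
\end{equation}
The second relation in \eqref{geom} gives
\begin{equation}\label{s2}
|b'|\lesssim\beta D\lesssim|b'|+\beta^{1/2}\big(|b|^{1/2}+\beta^{1/4}+\ka\big)\lesssim|b'|+\beta^{1/2}m,
\end{equation}
and therefore
\begin{equation}\label{s3}
|D'|\lesssim1,\qquad |m'|\lesssim\mu^2,\qquad m\lesssim\ka+|b|^{1/2}+|b'|^{1/3}+\beta^{1/4}.
\end{equation}
The function $b$ has two arcs of monotonicity, and $|\{m\leq t\}|\lesssim t\beta^{-1/2}$. Hence \eqref{s2} implies, for each fixed $n>2$,
\begin{equation}\label{s4}
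\int\beta D\,m^{-n}\lesssim\mu^{2-n}.
\end{equation}

We denote by $\HH$ the space $H^1(\Gamma)$ with the norm
\[
\|g\|_\HH^2=\|g'\|_2^2+\ka^2\|g\|_2^2+\|g/D\|_2^2,
\]
and by $\HH^*$ its dual. The Sobolev inequality on an interval of length comparable to $\min(D,1/\ka)$ gives
\begin{equation}\label{sob}
|g|\lesssim\min(D,1/\ka)^{1/2}\,\|g\|_\HH.
\end{equation}
Multiplication by a $C^1$ function is bounded on $\HH$.

\section{The operator $\A$ in weighted spaces}\label{sec3}

\begin{Lemma}
Let $u=\A^{-1}g$. Then
\begin{equation}\label{coer}
\|u'\|_2^2+\|mu\|_2^2\lesssim\int|gu|.
\end{equation}
Moreover, if $1\leq p\leq\infty$ and $h$ is one of the weights $1$, $m^{-2}$, $D^{-1/2}$, $\min(D,1/\ka)^{-1/2}$, then
\begin{equation}\label{wt}
\|hm^2u\|_p+\|hmu'\|_p+\|hu''\|_p\lesssim\|hg\|_p.
\end{equation}
\end{Lemma}

\begin{proof}
Let $I$ be an interval of length $1/m(z_0)$ centered at $z_0$. By \eqref{s3}, $m\asymp m(z_0)$ on $I$. We claim that the mean of $P=\ka^2+b^2/m^2$ on $I$ is $\gtrsim m(z_0)^2$. This is clear if $m(z_0)$ is below a fixed constant. Otherwise we expand $b$ to second order, and absorb the remainder $O(\beta m^{-3})$ by using $\beta\lesssim|b'|+|b''|$. The mean of $b^2$ is then bounded below by a multiple of
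\[
\big(b^2+|b'|^2m^{-2}+\beta^2m^{-4}\big)(z_0),
\]
and the claim follows from the last inequality in \eqref{s3}. Consequently,
\begin{equation}\label{loc}
m(z_0)\sup_I|u|^2\lesssim\int_I|u'|^2+P|u|^2,\qquad \|mu\|_2^2\lesssim\int|u'|^2+P|u|^2.
\end{equation}

Let $\chi=b/m^2$, so that $|\chi|\leq1$ and $|\chi'|\lesssim m$. For a large fixed $N$,
\[
\re\int(\A u)(N-i\chi)\bar u\geq N\big(\|u'\|_2^2+\ka^2\|u\|_2^2\big)+\|bu/m\|_2^2-C\|u'\|_2\|mu\|_2\gtrsim\|u'\|_2^2+\|mu\|_2^2.
\]
This proves \eqref{coer}.

Now let $G=G(\cdot,y)$ be the Green function of $\A$, and let $\rho$ be the distance from $y$ in the metric $m\,|dz|$. We repeat the last computation with the multiplier $(N-i\chi)e^{2\gamma\rho}\bar G$. If $\gamma>0$ is small, the additional terms are absorbed, and
\[
\|(e^{\gamma\rho}G)'\|_2^2+\|me^{\gamma\rho}G\|_2^2\lesssim|G(y,y)|.
\]
By \eqref{loc}, $|G(z,y)|\lesssim(m(z)m(y))^{-1/2}e^{-\gamma\rho}$. By \eqref{s1} and \eqref{s3}, the ratios $m(z)/m(y)$, $D(z)/D(y)$ and their inverses are $\lesssim1+\rho$. Since $|G''|\lesssim m^2|G|$ away from $y$, we conclude that
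\[
m(z)|G(z,y)|+|\partial_zG(z,y)|\lesssim e^{-\gamma\rho/2}.
\]
The kernels that map $hg$ to $hm^2u$ and to $hmu'$ are thus bounded by $C\min(m(z),m(y))e^{-\gamma\rho/4}$. Schur's test bounds the first two terms in \eqref{wt}, and the equation bounds the third.
\end{proof}

Next we compare $i\beta\A^{-1}$ with division by $V-c$. We set
\begin{gather*}
\e=\mu^2/\beta\leq4d^2,\qquad r=(V-c-i\e)^{-1},\qquad \Omega=\{|V-c|\leq4d^2\},\\
[g]=\e^{1/2}\|rg\|_2,\qquad |g|_\Omega=d^{-1/2}\sup_\Omega|g|,\qquad \vartheta=\min\big(1,(\ka d)^{-1/2}\big).
\end{gather*}
Since $|r|\asymp\beta/m^2$, it follows from \eqref{s4} and \eqref{sob} that
\begin{equation}\label{br}
[g]+|g|_\Omega\lesssim\|gD^{-1/2}\|_\infty\lesssim\vartheta\|g\|_\HH.
\end{equation}

\begin{Lemma}
Let $g,h\in\HH$ and $u=\A^{-1}g$. Then
\begin{gather}
\Big|\int_\Omega rgh\Big|\lesssim|g|_\Omega\|h\|_\HH+|h|_\Omega\|g\|_\HH,\label{pv}\\
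\Big|\int(i\beta u-rg)h\Big|\lesssim\vartheta\big(\beta^{1/2}\|u'\|_2+[g]\big)\|h\|_\HH,\label{app}\\
\beta^{1/2}\big(\|u'\|_2+\mu\|u\|_2\big)+\beta\|u\|_{\HH^*}\lesssim\|g\|_\HH.\label{kato}
\end{gather}
\end{Lemma}

\begin{proof}
Fix a small $\gamma>0$. As $|\Omega|\lesssim d$, the part of $\Omega$ where $|r|\leq(\gamma d^2)^{-1}$ contributes $O(|g|_\Omega|h|_\Omega)$ to \eqref{pv}. It remains to consider the case $\e<\gamma d^2$ and the set $\{|V-c|<\gamma d^2\}$. On this set $|V'|\asymp d$, by \eqref{s2}. If it is not empty, it consists of two arcs, each mapped onto $(-\gamma d^2,\gamma d^2)$ by $t=V-c$. We take $t$ as the variable and subtract from $gh/|V'|$ its value at $t=0$. The integral of $(t-i\e)^{-1}$ over a symmetric interval has modulus at most $\pi$. By the $1/2$-H\"older continuity of $gh$, each arc thus contributes at most a multiple of
\[
d^{-1}\sup_\Omega|gh|+d^{-1/2}\|(gh)'\|_{L^2(\Omega)}.
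\]
This proves \eqref{pv}.

The equation for $u$ can be written as $i\beta u-rg=r\big(u''+(\mu^2-\ka^2)u\big)$. Hence the left side of \eqref{app} is at most
\[
\|u'\|_2\|(rh)'\|_2+\mu^2\|u\|_2\|rh\|_2.
\]
By \eqref{s1} and \eqref{s2}, $|r|\leq\beta^{1/2}\vartheta$ and $|r'|\lesssim\mu|r|$. Moreover $\mu\|rh\|_2=\beta^{1/2}[h]$, and \eqref{wt} gives $\beta^{1/2}\mu\|u\|_2\lesssim[g]$. With \eqref{br}, this yields \eqref{app}.

Outside $\Omega$ we have $|r|\lesssim D^{-2}$. Therefore
\[
\beta\Big|\int uh\Big|\lesssim\big(\beta^{1/2}\|u'\|_2+\|g\|_\HH\big)\|h\|_\HH.
\]
Taking $h=\bar g$ and using $\|u'\|_2^2\leq\re\int u\bar g$, we obtain \eqref{kato}.
\end{proof}

\section{The uniform estimate for the linear problem}\label{sec4}

\begin{Theorem}\label{lap}
Let $(V_0,\ka_0)$ be admissible. There exist $\delta,C>0$ such that
\[
\|\phi\|_\HH\leq C\|\T\phi\|_{\HH^*},\qquad \phi\in\HH,
\]
whenever $\|V-V_0\|_{C^3}\leq\delta$, $\ka\geq\ka_0$, $\beta>0$ and $c\in\mathbb R$.
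\end{Theorem}

\subsection{Two preliminary results}

Consider the form
\[
\mathcal R(\phi,h)=\int\phi'h'+\ka^2\phi h+rV''\phi h.
\]

\begin{Lemma}\label{gar}
If $\|\phi\|_\HH=1$, then $1\lesssim|\mathcal R(\phi,\bar\phi)|+|\phi|_\Omega+\|\phi\|^2_{L^2(\Gamma\setminus\Omega)}$.
\end{Lemma}

\begin{proof}
Let $z_*$ be a critical point whose value is closest to $c$, so that $|V(z_*)-c|\leq d^2$. Outside $\Omega$, the function $V-c$ has the sign of $V-V(z_*)$ and its modulus exceeds $\e$. In a fixed neighborhood of $z_*$ this is the sign of $V''$, while outside that neighborhood $D\gtrsim1$. Hence
\[
V''\re r\geq C^{-1}D^{-2}-C\qquad\text{on }\Gamma\setminus\Omega.
\]
On $\Omega$ we use \eqref{pv} and $\|\phi/D\|_{L^2(\Omega)}\lesssim|\phi|_\Omega$.
\end{proof}

The next lemma says that a source which causes little dissipation must be small in the critical layers. Here and below we omit the index of a sequence, and we pass to subsequences freely.

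\begin{Lemma}\label{van}
Consider a sequence along which $\beta\to\infty$, while $\ka d$ and $\|g\|_\HH$ remain bounded. Assume that $u=\A^{-1}g$ satisfies
\begin{equation}\label{diss}
\beta\big(\|u'\|_2^2+\ka^2\|u\|_2^2\big)\to0.
\end{equation}
Then $d^{-1/2}\sup_{\{m\leq N\mu\}}|g|\to0$ for every fixed $N$, and $[g]\to0$.
\end{Lemma}

\begin{proof}
Since $\ka\lesssim1/d\leq(\beta d)^{1/3}$, we have $\mu^3\asymp\beta d\to\infty$. Take points $z_0$ with $m(z_0)\leq N\mu$, and regard
\[
\tilde u=\mu^2d^{-1/2}u,\qquad \tilde g=d^{-1/2}g,\qquad \tilde b=\mu^{-2}b
\]
as functions of $y=\mu(z-z_0)$. They satisfy $-\tilde u''+(\ka/\mu)^2\tilde u+i\tilde b\tilde u=\tilde g$.

We have $D\lesssim dm/\mu$ by \eqref{s1}. Thus $\tilde u$ and $\tilde g(0)$ are bounded, by \eqref{wt} and \eqref{sob}. By \eqref{diss}, $\tilde u'$ and $(\ka/\mu)\tilde u$ tend to zero in $L^2$, so $\tilde u$ tends locally uniformly to a constant $u_0$. Since $\mu d\geq1$, $\tilde g'$ is bounded in $L^2$, and $\tilde g$ tends locally uniformly to some $g_0$ with $g_0'\in L^2(\mathbb R)$.

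By Taylor's formula, $\tilde b$ tends to a polynomial $b_0$ of degree at most two. If $b_0$ were constant, we would have $b'(z_0)=o(\mu^3)$ and $b''(z_0)=o(\mu^4)$, hence $\beta=o(\mu^4)$. Then \eqref{s2} would give $\beta d=o(\mu^3)$, which is false. The limiting equation $ib_0u_0=g_0$ therefore forces $u_0=0$ and $g_0=0$. This proves the first assertion.

The second follows because, by \eqref{s4},
\[
[g]^2\asymp\mu^2\beta\int|g|^2m^{-4}\lesssim d^{-1}\sup_{\{m\leq N\mu\}}|g|^2+N^{-1}\|g\|_\HH^2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{lap}}

If the theorem is false, there is a sequence with $V\to V_0$ in $C^3$, $\|\phi\|_\HH=1$ and $\|\T\phi\|_{\HH^*}\to0$. Set $g=V''\phi$, $u=\A^{-1}g$ and $\zeta=-i\beta u$, so that
\begin{equation}\label{zeta}
-\phi''+\ka^2\phi=\zeta+\T\phi,\qquad \A\zeta+i\beta V''\phi=0.
\end{equation}

{\em Step 1. Reduction to bounded $\ka d$.} Suppose that $\ka d\to\infty$. Then $\vartheta\to0$, and \eqref{br}, \eqref{app} and \eqref{kato} give $|\phi|_\Omega\to0$ and $\mathcal R(\phi,\bar\phi)\to0$. Either $\ka\to\infty$ and $\|\phi\|_2\to0$, or $d\to\infty$ and eventually $\Omega=\Gamma$. Both cases contradict Lemma \ref{gar}. We may thus assume that $\ka d$ is bounded, and then so are $d$ and $c$.

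{\em Step 2. The dissipation is small.} We multiply the second equation in \eqref{zeta} by $\bar\zeta/K-\bar\phi$, integrate, and take the real part:
\begin{equation}\label{arn}
\begin{split}
&\int\frac{|\zeta'|^2+\ka^2|\zeta|^2}{K}-\frac12\int\Big(\frac1K\Big)''|\zeta|^2-\re\int(\zeta'\bar\phi'+\ka^2\zeta\bar\phi)\\
&\qquad=-\beta\int\Big(V+\frac{V''}K-c\Big)\im(\zeta\bar\phi).
\end{split}
\end{equation}
We have $V+V''/K\to0$ in $C^1$, and $\zeta$ is bounded in $\HH^*$ by \eqref{kato}. The first equation in \eqref{zeta} shows that $\im\int\zeta\bar\phi\to0$. Hence the right side of \eqref{arn} is $o(\beta)$.

Suppose that $\beta$ is bounded. Then $\ka$, $1/d$ and $1/\beta$ are bounded too, and $\zeta$ is bounded in $H^2$. Thus $\zeta$ and $\phi$ converge in $H^1$, with $-\phi''+\ka^2\phi=\zeta$ in the limit. There \eqref{arn} reads $Q_2(\zeta)=0$, so both limits vanish. This contradicts $\|\phi\|_\HH=1$.

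We may therefore assume that $\beta\to\infty$, so that $\mu\to\infty$ and $\e\to0$. By \eqref{kato}, the second and third terms in \eqref{arn} are $O(\beta\mu^{-2})$ and $O(\beta^{1/2})$. Hence \eqref{diss} holds. By Lemma \ref{van} and \eqref{app},
\begin{equation}\label{ray}
\mathcal R(\phi,h)\to0,\qquad\text{uniformly for }\|h\|_\HH\leq1.
\end{equation}
To contradict Lemma \ref{gar}, it now suffices to prove that $\|\phi\|_\infty\to0$ and $|\phi|_\Omega\to0$.

{\em Step 3. The limit on the whole circle.} If $\ka\to\infty$, then $\|\phi\|_\infty\to0$ by \eqref{sob}. Otherwise, let $\ka\to\ka_1$, $c\to c_0$ and $\phi\to\phi_0\in H^1$, uniformly. By \eqref{ray},
\begin{equation}\label{ray0}
-\phi_0''+\ka_1^2\phi_0+\frac{V_0''}{V_0-c_0}\phi_0=0
\end{equation}
away from the zeros of $V_0-c_0$. At a double zero we have $\phi_0=0$, by \eqref{sob}. A simple zero is a limit of zeros of $b$, so $V_0''\phi_0=0$ there by Lemma \ref{van}. Then the value subtracted in the proof of \eqref{pv} tends to zero. No Dirac mass appears in the limit of $rg$, and \eqref{ray0} holds across each simple zero.

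If $c_0=0$, equation \eqref{ray0} gives $Q_1(\phi_0)=0$. If $c_0\neq0$, then $V_0''=-Kc_0\neq0$ at the zeros, so $\phi_0$ vanishes at all of them. By Hardy's inequality we may multiply \eqref{ray0} by $\bar\phi_0$ and integrate between the zeros, or over $\Gamma$ if there are none. This gives
\[
\int\Big|\phi_0'-\frac{V_0'}{V_0-c_0}\phi_0\Big|^2+\ka_1^2|\phi_0|^2=0.
\]
In both cases $\phi_0=0$. Thus $\|\phi\|_\infty\to0$, and we are done unless $d\to0$.

{\em Step 4. The limit near a critical point.} Let $d\to0$. Then $\Omega$ lies within distance $O(d)$ of the point $z_*$ from Lemma \ref{gar}, and $|V''|\asymp1$ on it. If $\e\gtrsim d^2$, then $m\lesssim\mu$ on $\Omega$, and Lemma \ref{van} gives $|\phi|_\Omega\to0$.

Let instead $\e/d^2\to0$, and put $y=(z-z_*)/d$. Then $(V-c)/d^2\to\alpha(y^2-y_0)$, with $\alpha\neq0$. We have $y_0\neq0$, because $\beta^{-1/4}+\ka\beta^{-1/2}\leq2\e^{1/2}=o(d)$. The functions $d^{-1/2}\phi$ tend locally uniformly to some $\Phi(y)$, with $\Phi'$ and $\Phi/(1+|y|)$ in $L^2(\mathbb R)$. If $y_0>0$, Lemma \ref{van} gives $\Phi(\pm\sqrt{y_0})=0$. We use \eqref{ray} with $h=d^{1/2}H(y)$, $H\in C_c^\infty(\mathbb R)$. As in Step 3, we obtain
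\[
-\Phi''+\ka_2^2\Phi+\frac{2\Phi}{y^2-y_0}=0\quad\text{on }\mathbb R,\qquad \ka_2=\lim\ka d.
\]
The last term is in $L^2$ by Hardy's inequality, so $\Phi\in C^1$. Multiplying by $\bar\Phi$ and integrating over $\{y^2>y_0\}$, where the potential is positive, we find that $\Phi=0$ on that set. If $y_0>0$, it follows that $\Phi=\Phi'=0$ at $\sqrt{y_0}$. On compact subsets of $(-\sqrt{y_0},\sqrt{y_0}]$ the equation gives
\[
|\Phi''(y)|\leq C\sup_{[y,\sqrt{y_0}]}|\Phi'|,
\]
so $\Phi=0$ there as well, by Gronwall's lemma. Hence $|\phi|_\Omega\to0$, and the proof is complete. \qed

\section{Some consequences of Theorem \ref{lap}}\label{sec5}

The profile that corresponds to the force \eqref{f0} is
\[
U_a(z)=\big(V_a(z),V_a(z-\pi/2),0\big).
\]
If $0<|k|<\sqrt2$, then $k$ lies on a coordinate axis, and the component of $U_a$ along $k$ is a translate of $V_a$. For every $k\neq0$, this component is within $O(a)$ of a translate of $\cos z$. We apply Theorem \ref{lap} first to $(\cos z,\sqrt2)$, then fix $a>0$ small, and finally apply it to $(V_a,1)$. This shows that the following condition holds, with one constant, throughout a $C^3$ neighborhood of $U_a$.

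\begin{Hypothesis}\label{H1}
For every $k\neq0$, the component $V$ of $U$ along $k$ belongs to $\mathcal V$. The estimate of Theorem \ref{lap} holds for $\ka=|k|$, uniformly in $k$, $\beta>0$ and $c\in\mathbb R$.
\end{Hypothesis}

Under this hypothesis, each mode of \eqref{lin} is uniquely solvable for $q\in L^1$, by the Fredholm alternative. For $k=0$, we require $q$ to have zero mean.

We now introduce the norms. Let $\jp k=\max(1,|k|)$, and define
\[
J_kw=(\ka w_\parallel,w_\perp,\ka w_3)\quad(k\neq0),\qquad J_0w=w,\qquad E_k=\{|k\cdot U'|\geq1/4\},
\]
\[
\|h\|_{Z_k}=\|h\|_\infty+R^{1/12}\|h\|_{L^4(E_k)},\qquad \|q\|_{Z_k^*}=\sup_{\|h\|_{Z_k}\leq1}\int|q||h|\leq\|q\|_1.
\]
Sources are measured by $\|q\|_{Y_k}=\jp k^{-1}\|J_kq\|_{Z_k^*}$. For velocities, if $k\neq0$, we set
\begin{align*}
\|w\|_{X_k}&=\|J_kw\|_{Z_k}+R^{1/12}\|J_kw\|_1+\ka^{-1}\|J_kw'\|_1+R^{1/3}\|w_3\|_\infty,\\
\|w\|_{M_k}&=R^{-1/12}\|w\|_{4/3}+\|w\|_{L^1(\{|k\cdot U'|<1/2\})}+R^{-1/3}\|w'\|_1+\|w_3\|_\infty.
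\end{align*}
If $k=0$, then $w_3=0$, and we set $\|w\|_{X_0}=\|w\|_\infty+\|w'\|_1$ and $\|w\|_{M_0}=R^{-1/12}\|w\|_{X_0}$.

\begin{Corollary}\label{cor1}
Under Hypothesis \ref{H1}, for every $k$ and $s\in i\mathbb R$, the solution of \eqref{lin} satisfies
\[
\|w\|_{X_k}\lesssim\|q\|_{Y_k}.
\]
\end{Corollary}

\begin{proof}
For $k=0$ we have $\|w'\|_2^2\leq\|q\|_1\|w\|_\infty\lesssim\|q\|_1\|w'\|_2$, which suffices. Let $k\neq0$ and $\|q\|_{Y_k}=1$. The $Z_k^*$ norms of $q_\parallel$, $q_3$ and $q_\perp/\ka$ are then at most one.

{\em Step 1. The stream function.} The function $\theta=(\beta D/m^3)^{1/4}$ is bounded, by \eqref{s1}. On $E_k$ we have $\beta D\gtrsim|b'|\gtrsim R$, so that
\[
R^{1/3}\int_{E_k}\theta^4\lesssim\int(\beta D)^{4/3}m^{-3}\lesssim\mu^{2/3}\int\beta D\,m^{-8/3}\lesssim1.
\]
Thus $\|\theta\|_{Z_k}\lesssim1$. Next, we observe that
\[
\frac{D^{1/2}}m\lesssim\Big(\frac\mu\beta\Big)^{1/2}\theta,\qquad
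\frac{\min(D,1/\ka)^{1/2}}m\leq\frac{\ka^{-1/2}(\ka D)^{1/3}}m=\ka^{-1/2}R^{-1/3}\theta^{4/3}.
\]
Put $\tau=\min\big((\mu/\beta)^{1/2},\ka^{-1/2}R^{-1/3}\big)$. If $\|g\|_\HH\leq1$ and $u=\A^{-1}g$, then \eqref{wt} and \eqref{sob} give $|u'|+\ka|u|\lesssim\tau\theta$. Since $\int g\,\A^{-1}F=\int(i\ka q_3u+q_\parallel u')$, we get $\|\A^{-1}F\|_{\HH^*}\lesssim\tau$. By \eqref{T} and Hypothesis \ref{H1},
\begin{equation}\label{phi}
\|\phi\|_\HH\lesssim\tau,\qquad \|w_3\|_\infty\lesssim\ka^{1/2}\tau\leq R^{-1/3}.
\end{equation}

{\em Step 2. The terms generated by $\phi$.} By \eqref{os} and \eqref{phi}, both $\omega-\A^{-1}F$ and $w_\perp-\A^{-1}q_\perp$ have the form $u=\beta\A^{-1}g$, with $\|g\|_\HH\lesssim\tau$. For such $u$, \eqref{wt} gives
\[
|u|\lesssim(\mu\beta D)^{1/2}m^{-2}\lesssim\theta\mu/m.
\]
Moreover $\A u'=\beta g'-ib'u$. Using \eqref{wt} with $p=1$, and $\mu D\geq1$, we find
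\[
\|u'\|_1\lesssim\Big(\mu^2\int\beta D\,m^{-4}\Big)^{1/2}+\mu\int\beta D\,m^{-3}.
\]
In view of \eqref{s4}, we obtain
\begin{equation}\label{lift}
\|u\|_{Z_k}+\mu^{1/2}\|u\|_2+\|u'\|_1\lesssim1.
\end{equation}

{\em Step 3. The terms generated directly by $q$.} Put $\sigma=\mu^{-5/12}\ka^{-1/12}$. As $\ka\leq\mu$ and $R\ka\leq\mu^4$,
\begin{equation}\label{sig}
\mu^{-1/2}\leq\sigma,\qquad R^{1/12}\mu^{-3/4}\leq\sigma,\qquad \ka^{1/2}\sigma\leq1,\qquad R^{1/12}\ka^{1/4}\sigma\leq1.
\end{equation}
The first two inequalities, with interpolation, give $\|h\|_{Z_k}\lesssim\sigma(\|h'\|_2+\mu\|h\|_2)$. Hence \eqref{coer} yields
\begin{equation}\label{dir}
\|(\A^{-1}h)'\|_2+\mu\|\A^{-1}h\|_2\lesssim\sigma\|h\|_{Z_k^*}.
\end{equation}
In particular, $u=\A^{-1}q_\perp$ satisfies $\|u\|_{Z_k}\lesssim\ka\sigma^2$ and $\|u\|_2+\ka^{-1}\|u'\|_2\lesssim\sigma$. Together with \eqref{lift} and \eqref{sig}, this bounds the contribution of $w_\perp$ to $\|w\|_{X_k}$.

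By \eqref{wt} we also have $\|(\A^{-1}g)'\|_{Z_k}\lesssim\sigma\|g\|_2$, so $\|\A^{-1}q_\parallel'\|_2\lesssim\sigma$ by duality. With \eqref{lift} and \eqref{dir}, this gives $\|\omega\|_2\lesssim\sigma$. Thus $h=\ka(w_\parallel,w_3)$ satisfies $\|h\|_2+\ka^{-1}\|h'\|_2\lesssim\sigma$, and therefore
\[
\|h\|_\infty\lesssim\ka^{1/2}\sigma,\qquad \|h\|_4\lesssim\ka^{1/4}\sigma.
\]
We conclude by \eqref{sig} and \eqref{phi}.
\end{proof}

\begin{Corollary}\label{cor2}
Assume Hypothesis \ref{H1}, and let $s=0$ and $k\neq0$. Then
\[
\ka^{-1}\|w\|_{M_k}+R^{-1/3}\|w\|_{X_k}\lesssim\min\big(R^{-1/3}\|q\|_{Y_k},\ \ka^2R^{-1}\|q\|_{C^2}\big).
\]
\end{Corollary}

\begin{proof}
Now $c=0$, so $d\gtrsim1$, $\mu\gtrsim\beta^{1/3}$ and $\tau\asymp\ka^{-1/2}R^{-1/3}$. Moreover $m^2\gtrsim R/\lambda$, where $\lambda=(|V|+R^{-1/3})^{-1}$. The zeros of $V$ are simple, so $\|\lambda\|_{4/3}\lesssim R^{1/12}$. Also, $\lambda\leq2$ where $|k\cdot U'|<1/2$.

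Let $\|q\|_{Y_k}=1$. By \eqref{wt} and \eqref{sob}, the functions $u$ of Step 2 above satisfy
\[
|u|\lesssim\beta\ka^{-1/2}\tau\,m^{-2}\lesssim R^{-1/3}\lambda.
\]
By \eqref{phi} and \eqref{dir},
\[
\|w_\parallel\|_2+\|w_3\|_\infty+\|\A^{-1}q_\perp\|_2\lesssim\ka R^{-1/3}.
\]
Finally, $\|w'\|_1\leq\ka\|w\|_{X_k}$. This proves the first bound.

For the second, put $N=\ka^2R^{-2/3}\|q\|_{C^2}$. The $\HH$ norms of $F/\beta$ and $q_\perp/\beta$ are $\lesssim\ka R^{-1}\|q\|_{C^2}\lesssim N\tau$. By \eqref{kato} and Hypothesis \ref{H1}, also $\|\phi\|_\HH\lesssim N\tau$. After division by $N$, \eqref{phi} holds, and both $\omega$ and $w_\perp$ are of the form considered in Step 2. The preceding estimates then apply unchanged.
\end{proof}

\section{From the equation on the graph to the Navier--Stokes equations}\label{sec6}

\begin{Theorem}\label{main}
Let $a>0$ be fixed as in Section \ref{sec5}. There exist $\delta,C>0$ such that the following holds for every divergence free force $f$ on $\mathbb T^3$ with zero mean and $\|f-f_a\|_{C^{10}}<\delta$, and for every $\nu\in(0,1]$. Equation \eqref{ns} has a steady state $u_\nu$ with
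\[
\|\nu u_\nu-U\|_\infty\leq C\nu^{4/3}.
\]
All eigenvalues of the linearization at $u_\nu$ have negative real part. Every solution that starts sufficiently close to $u_\nu$ in $H^2$ is global and converges to $u_\nu$ exponentially in $H^2$.
\end{Theorem}

We need the following lemma, which is proved in Section \ref{sec8}.

\begin{Lemma}\label{bil}
If $B\big(v(z)e^{il\cdot x},w(z)e^{ik\cdot x}\big)=q(z)e^{i(k+l)\cdot x}$, then
\[
\|q\|_{Y_{k+l}}\lesssim\jp l^2\,\|v\|_{M_l}\|w\|_{X_k}.
\]
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{main}]
For small $\delta$, Hypothesis \ref{H1} holds. If $w=\sum w_k(z)e^{ik\cdot x}$, we define
\[
\|w\|_{X^n}=\sum\jp k^n\|w_k\|_{X_k},\qquad \|w\|_M=\sum\jp k^2\|w_k\|_{M_k},\qquad \|w\|_*=\|w\|_M+R^{-1/3}\|w\|_{X^3}.
\]
We define $Y^n$ in the same way as $X^n$. Lemma \ref{bil} gives
\begin{equation}\label{B}
\|B(v,w)\|_{Y^0}\lesssim\|v\|_M\|w\|_{X^0},\qquad \|B(v,w)\|_{Y^3}\lesssim\|v\|_M\|w\|_{X^3}+\|w\|_M\|v\|_{X^3}.
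\end{equation}
For the second inequality, we use the symmetry of $B$ to put the factor with the smaller wave number in $M$.

Let $S$ be the solution operator of \eqref{lin} for $s=0$. We claim that
\begin{equation}\label{SB}
\|SB(v,w)\|_*\lesssim\|v\|_*\|w\|_*.
\end{equation}
Corollaries \ref{cor1} and \ref{cor2}, together with \eqref{B}, control everything except the $M_0$ norm of the mode $k=0$. For that mode, $B(v,w)^\wedge=\partial_z(v_3w+w_3v)^\wedge$. Hence its $X_0$ norm is bounded by a multiple of
\[
\|(v_3w+w_3v)^\wedge\|_1\lesssim R^{1/12}\|v\|_M\|w\|_M,
\]
and \eqref{SB} follows.

By Corollary \ref{cor2}, the field $v^0=RS(f-f^\wedge)$ satisfies
\[
\|v^0\|_*\lesssim\sum_{k\neq0}|k|^5\|f_k\|_{C^2}\lesssim\delta\sum_{k\neq0}|k|^{-3}\lesssim\delta.
\]
Thus, if $\delta$ is small, independently of $R$, the map $v\mapsto v^0-\frac12SB(v,v)$ is a contraction on a ball $\|v\|_*\leq C\delta$ of real divergence free fields with zero mean. Its fixed point solves \eqref{veq} and satisfies $\|v\|_\infty\lesssim R^{1/3}$. By elliptic regularity it is of class $C^{11}$. The field $u_\nu=\nu(RU+v)$ is a steady state of \eqref{ns}, and it obeys the stated bound.

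To prove stability, we consider the eigenvalue problem
\begin{equation}\label{eig}
sw-\Delta w+B(\bar u,w)+\nabla p=0,
\end{equation}
as $\bar u$ moves along the segment from $0$ to $RU$, and then along the segment from $RU$ to $RU+v$. On the first segment there is no eigenvalue on the imaginary axis. This follows from \eqref{os}, since Hypothesis \ref{H1} holds for all $\beta>0$, and it is evident for $k=0$ and for $\bar u=0$.

On the second segment, let $\bar u=RU+tv$ and $s\in i\mathbb R$. An eigenfunction is of class $C^{11}$, so it belongs to $X^0$. It solves \eqref{lin} with $q=-tB(v,w)$. By Corollary \ref{cor1} and \eqref{B},
\[
\|w\|_{X^0}\lesssim\delta\|w\|_{X^0},
\]
which is impossible for small $\delta$.

For fixed $R$, the operators in \eqref{eig} have compact resolvent and depend continuously on $\bar u$ in the norm resolvent sense. Multiplying \eqref{eig} by $\bar w$, we see that their eigenvalues in the right half plane stay in a bounded set. The total multiplicity of these eigenvalues is therefore constant along the path \cite[Section IV.3]{Ka}, and it is zero at $\bar u=0$.

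Finally, we use the principle of linearized stability \cite[Theorem 5.1.1]{He}. It states that an equilibrium of a semilinear equation with sectorial linear part is exponentially stable if the spectrum of the linearization lies in $\{\re s<-\gamma\}$ for some $\gamma>0$. It applies with base space $H^1$ and phase space $H^2$, because $B$ is bounded from $H^2\times H^2$ to $H^1$.
\end{proof}

\begin{Corollary}
On the two-dimensional torus $(\mathbb R/\ell_1\mathbb Z)\times\Gamma$, with $\ell_1\leq2\pi$, equation \eqref{ns} has an exponentially stable steady state for every $\nu\in(0,1]$ and every force in a fixed $C^{10}$ neighborhood of $(\cos z+9a\cos3z,0)$.
\end{Corollary}

\begin{proof}
We complete the force $(f_1,f_3)$ by $f_2=\sin z-9a\sin3z$ and apply Theorem \ref{main}. The contraction preserves the fields that do not depend on $x_2$, so $u_\nu$ is one of them. For solutions that do not depend on $x_2$, the components $(u_1,u_3)$ solve the two-dimensional equations. Their stability thus follows from that of $u_\nu$.
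\end{proof}

\section{A basin of attraction that does not shrink}\label{sec7}

The notation of this section is independent of the previous ones. Let $\Sigma$ be a sphere with a smooth Riemannian metric, scaled so that the first nonzero eigenvalue of $-\Delta$ is $1$. Integrals are over $\Sigma$, and $\|\cdot\|$ is the $L^2$ norm. We write $\bar\nabla$ for the rotated gradient, and $\G=(-\Delta)^{-1}$ on functions with zero mean.

\begin{Hypothesis}\label{H2}
The eigenvalue $1$ is simple. Its normalized eigenfunction $e$ has exactly two critical points, both nondegenerate.
\end{Hypothesis}

This holds for generic metrics near the round one. Indeed, generic metrics have simple spectrum \cite{Uh}, and $e$ is then $C^2$ close to a first spherical harmonic. The graph associated with $e$ consists of one edge.

We take the viscous term to be given by the Hodge Laplacian, and we denote by $g$ the curl of the force, which has zero mean. If both time and vorticity are measured in units of $\nu^{-1}$, the Navier--Stokes equations become
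\begin{equation}\label{vort}
\partial_t\omega+R\,\bar\nabla\psi\cdot\nabla\omega=\Delta\omega+g,\qquad \psi=\G\omega,\qquad \int\omega=0.
\end{equation}
This is the fast advection equation of \cite{CF}, with a Hamiltonian that depends on the solution. Averaging over its level sets gives the steady equation on the graph,
\begin{equation}\label{avg}
\omega^*=-\Delta\psi^*=F(\psi^*),\qquad F'(h)\int_{\{\psi^*>h\}}\omega^*=\int_{\{\psi^*>h\}}g.
\end{equation}

\begin{Theorem}\label{sphere}
Assume Hypothesis \ref{H2}. There exist $\delta,C>0$ such that, if $\|g-e\|_{C^2}<\delta$, then \eqref{avg} has a solution $\omega^*$ with the following property. For every $R\geq1$, equation \eqref{vort} has a stable steady state $\omega_R$ with $\|\omega_R-\omega^*\|\leq C/R$. Every solution with $\|\omega(0)-e\|<\delta$ converges to $\omega_R$ exponentially in $L^2$.
\end{Theorem}

The proof uses a second lemma, which is also postponed to Section \ref{sec8}.

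\begin{Lemma}\label{graph}
Let $\eta>0$. If $\|g-e\|_{C^2}$ is small enough, there are a solution of \eqref{avg}, with $\int\psi^*=0$, and a Lipschitz function $\varphi$ such that
\[
\rho:=\Delta\omega^*+g=\bar\nabla\psi^*\cdot\nabla\varphi,\qquad
\|\psi^*-e\|_{C^4}+\|F'-1\|_{W^{1,\infty}(\mathbb R)}+\|\varphi\|_{W^{1,\infty}}\leq\eta.
\]
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{sphere}]
We take $\eta$ small and put
\[
\Psi=F^{-1},\qquad \xi=\omega-\omega^*,\qquad \alpha=\int\xi e,\qquad \sigma=\Psi(\omega)-\psi.
\]
Since $\Psi(\omega^*)=\psi^*$, we have $\|\sigma-(\xi-\G\xi)\|_{H^1}\lesssim\eta\|\nabla\xi\|$. Since the first eigenvalue is simple,
\begin{equation}\label{gap}
\|\xi\|^2-\int\xi\G\xi+\alpha^2\asymp\|\xi\|^2,\qquad \|\nabla\xi\|^2-\|\xi\|^2+\alpha^2\asymp\|\nabla\xi\|^2.
\end{equation}

{\em Step 1. Approach to the averaged solution.} We consider Arnold's functional \cite{A66}, the energy difference, and a corrector:
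\begin{gather*}
\mathcal C=\int\!\int_{\omega^*}^{\omega}\big(\Psi(y)-\psi^*\big)\,dy-\frac12\int\xi\G\xi,\qquad
\mathcal E=\int\xi\psi^*+\frac12\int\xi\G\xi,\\
\mathcal K=\int\varphi\,\big(\Psi(\omega)-\psi^*\big).
\end{gather*}
The advection term does not change $\mathcal C$ or $\mathcal E$. As $\int\psi^*\rho=0$, we get
\begin{align*}
\dot{\mathcal C}&=\int\sigma(\Delta\xi+\rho)=-\|\nabla\xi\|^2+\|\xi\|^2+O(\eta\|\nabla\xi\|^2)+\int\sigma\rho,\\
\dot{\mathcal E}&=-\int\xi\omega^*-\|\xi\|^2+\int\rho\,\G\xi.
\end{align*}
In particular, $\mathcal E-\alpha$ and $\dot{\mathcal E}+\alpha$ are both $O((\eta+\|\xi\|)\|\xi\|)$.

Next, $\int\psi\,\bar\nabla\psi\cdot\nabla\varphi=0$, and so
\[
\dot{\mathcal K}=R\int\sigma\rho+R\int\sigma\,\bar\nabla\G\xi\cdot\nabla\varphi+\int\varphi\,\Psi'(\omega)(\Delta\xi+\rho).
\]
Since $\Psi'(\omega^*)$ is a function of $\psi^*$, we have $\int\varphi\Psi'(\omega^*)\rho=0$. The last integral above is therefore $O(\eta\|\nabla\xi\|+\eta\|\nabla\xi\|^2)$.

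The term $\int\sigma\rho$ cancels in the derivative of
\[
\mathcal L=\mathcal C+\tfrac12\mathcal E^2-R^{-1}\mathcal K+C_1\eta^2R^{-2}.
\]
Take $C_1$ large. By \eqref{gap}, there are $\gamma,\delta_1>0$, independent of $R$ and of small $\eta$, such that
\[
\mathcal L\asymp\|\xi\|^2+\eta^2R^{-2},\qquad \dot{\mathcal L}\leq-\gamma\mathcal L+C\eta^2R^{-2},
\]
as long as $\|\xi\|\leq\delta_1$. If $\eta$ and $\delta$ are small, this condition persists for all times, and
\begin{equation}\label{close}
\|\xi(t)\|\lesssim \exp(-\gamma t/2)\,\|\xi(0)\|+\eta/R.
\end{equation}

{\em Step 2. Contraction.} Let $\omega^*+\xi_1$ and $\omega^*+\xi_2$ be two such solutions, and let $w=\xi_1-\xi_2$. Then
\[
\partial_tw+R\,\bar\nabla\psi^*\cdot\nabla\big(w-F'(\psi^*)\G w\big)+R\operatorname{div}\big(w\,\bar\nabla\G\xi_1+\xi_2\bar\nabla\G w\big)=\Delta w.
\]
We multiply by
\[
\Lambda w=\frac{w-F'(\psi^*)\G w}{F'(\psi^*)}+\psi^*\int w\psi^*
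\]
and integrate. The operator $\Lambda$ is symmetric, and the second term of the equation contributes zero. By \eqref{gap},
\[
\int w\Lambda w\asymp\|w\|^2,\qquad \int\nabla w\cdot\nabla\Lambda w\gtrsim\|\nabla w\|^2.
\]
We have $\|\nabla\G\xi_1\|_{L^4}\lesssim\|\xi_1\|$ and $\|w\|_{L^4}+\|\nabla\G w\|_{L^\infty}\lesssim\|\nabla w\|$. Hence the third term contributes at most
\[
CR\big(\|\xi_1\|+\|\xi_2\|\big)\|\nabla w\|^2.
\]
By \eqref{close}, this is absorbed after a time that depends only on $R$, provided $\eta$ is small. From then on $\int w\Lambda w$ decays exponentially.

Applying this to a solution and its time translates, we see that the solution converges exponentially in $L^2$ to a steady state $\omega_R$. The limit is the same for all the solutions considered, and it is stable, by the contraction and by continuous dependence on finite time intervals. The bound on $\omega_R-\omega^*$ follows from \eqref{close}.
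\end{proof}

\section{Proof of Lemmas \ref{bil} and \ref{graph}}\label{sec8}

\begin{proof}[Proof of Lemma \ref{bil}]
We have
\[
q=i(k\cdot v)w+v_3w'+i(l\cdot w)v+w_3v'.
\]
Since $|J_kw|\asymp|w|+|k\cdot w|+|k||w_3|$, we have $|J_{k+l}w|\lesssim\jp l|J_kw|$. Moreover, $|J_kw|\leq\jp k|w|$ and $\jp k\lesssim\jp l\jp{k+l}$. Hence
\[
\jp{k+l}^{-1}|J_{k+l}q|\lesssim\jp l^2\Big(|v||J_kw|+\jp k^{-1}|v_3||J_kw'|+|w_3||v'|\Big).
\]
The $L^1$ norms of the last two terms in parentheses are at most $\|v\|_{M_l}\|w\|_{X_k}$. The same holds for the first term if $l=0$ and $k\neq0$. If $l=k=0$, then $q=0$.

Now let $l\neq0$. The key observation is that
\[
\{|l\cdot U'|\geq1/2\}\subset E_k\cup E_{k+l}.
\]
In other words, at a critical layer of the steady state, at least one of the two coupled waves is sheared. If $\|h\|_{Z_{k+l}}\leq1$, H\"older's inequality therefore gives
\begin{align*}
\int|v||J_kw||h|&\leq\|v\|_{L^1(\{|l\cdot U'|<1/2\})}\|J_kw\|_\infty
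+\|v\|_{4/3}\Big(\|J_kw\|_{L^4(E_k)}+\|J_kw\|_\infty\|h\|_{L^4(E_{k+l})}\Big)\\
&\lesssim\|v\|_{M_l}\|J_kw\|_{Z_k}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma \ref{graph}]
{\em Step 1. Regularity of the averages.} Let $\mathcal U$ be a small closed ball about $e$ in the space of $C^4$ functions with zero mean. For $\psi\in\mathcal U$ and $q\in C^2$ with zero mean, define
\[
N_q(h)=\int_{\{\psi>h\}}q\ \Big/\int_{\{\psi>h\}}(-\Delta\psi).
\]
Let $T(x)$ be the period of the orbit of $\bar\nabla\psi$ through $x$. We claim that
\begin{equation}\label{reg}
\|N_q\|_{W^{1,\infty}}+\|N_q\circ\psi\|_{W^{2,\infty}}\lesssim\|q\|_{C^2},\qquad T\asymp1,\qquad |\nabla T|\lesssim1.
\end{equation}
Away from the extrema this follows by taking $\psi$ as a coordinate, since the denominator equals $\oint_{\{\psi=h\}}|\nabla\psi|$. The two extrema are treated alike, because $q$ and $\Delta\psi$ have zero mean.

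Near the maximum, with value $h_0$, take polar coordinates $(t,\theta)$ in a chart, and allow $t$ to be negative. Then $h_0-\psi=t^2P(t,\theta)$, with $P\asymp1$. By Taylor's formula, $P$ is bounded in $C^2$ and $tP$ in $C^3$, as functions of $t$. Hence $t\partial_tP$ is bounded in $C^2$, and $s=t\sqrt P$ is a $C^3$ coordinate on each line. The area element is $sJ(s,\theta)\,ds\,d\theta$, where $J\asymp1$ is bounded in $C^2$ with respect to $s$. Both $q$ and $J$ are invariant under $(s,\theta)\mapsto(-s,\theta+\pi)$, and
\[
\int_{\{\psi>h_0-s^2\}}q=s^2\int_0^1\int_0^{2\pi}y\,(qJ)(ys,\theta)\,d\theta\,dy,\qquad T=\frac12\int_0^{2\pi}J(s,\theta)\,d\theta.
\]
It follows that $N_q(h_0-s^2)=n(s)$, where $n$ is even and $\|n\|_{C^2}\lesssim\|q\|_{C^2}$. In particular, $|n'(s)|\lesssim s\|q\|_{C^2}$. The function $s=(h_0-\psi)^{1/2}$ satisfies $|\nabla s|+s|\nabla^2s|\lesssim1$, and \eqref{reg} follows.

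{\em Step 2. The averaged equation.} For $\psi\in\mathcal U$, define $F$ by $F'=N_g$ and $\int F(\psi)=0$, and set $\mathcal S_g(\psi)=\G F(\psi)$. By \eqref{reg}, $F(\psi)$ is bounded in $W^{3,\infty}$, so that
\[
\|\mathcal S_g(\psi)\|_{C^{4,1/2}}\lesssim\|g\|_{C^2}.
\]
The map $\mathcal S_g$ is linear in $g$, and it is continuous from $\mathcal U$ to $C^0$. It is therefore continuous and compact from $\mathcal U$ to $C^4$. Its fixed points solve \eqref{avg}. By the divergence theorem,
\begin{equation}\label{zero}
\int_{\{\psi>h\}}\big(\Delta F(\psi)+g\big)=0\qquad\text{for all }h.
\end{equation}

Let $g=e$, and suppose that $\psi=(1-t)e+t\mathcal S_e(\psi)$, with $0\leq t\leq1$. Put $\xi=F(\psi)-e$ and $\alpha=\int\xi e$. By \eqref{zero}, $\Delta\xi$ is orthogonal to $F(\psi)$ and to $\psi$. Since $-\Delta\psi=e+t\xi$, this means that
\[
\|\nabla\xi\|^2+\alpha=0,\qquad \alpha+t\|\xi\|^2=0.
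\]
If $\xi\neq0$, Poincar\'e's inequality forces $t=1$ and $\xi=\alpha e$, with $\alpha=-1$. Then $\psi=0$, which is not in $\mathcal U$. Thus $\psi=e$.

Consequently, the Leray--Schauder degree of $I-\mathcal S_e$ on every small ball about $e$ is one. For $g$ near $e$, the map $\mathcal S_g$ therefore has a fixed point $\psi^*$, which tends to $e$ in $C^4$ as $g\to e$ in $C^2$.

{\em Step 3. The corrector.} We have $F'-1=N_{g-\omega^*}$, and $g-\omega^*\to0$ in $C^2$. We extend $F$ affinely outside the range of $\psi^*$. By \eqref{reg}, $F'\to1$ in $W^{1,\infty}(\mathbb R)$ and $\omega^*\to e$ in $W^{3,\infty}$. Hence $\rho\to0$ in $W^{1,\infty}$.

By \eqref{zero}, $\rho$ has zero time average on each orbit of the flow $X_t$ of $\bar\nabla\psi^*$. Therefore
\[
\varphi(x)=\frac1{T(x)}\int_0^{T(x)}t\,\rho(X_t(x))\,dt
\]
solves $\bar\nabla\psi^*\cdot\nabla\varphi=\rho$. By \eqref{reg}, $\|\varphi\|_{W^{1,\infty}}\lesssim\|\rho\|_{W^{1,\infty}}$, and this completes the proof.
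\end{proof}

\end{document}
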